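\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{typearea}
\typearea{14}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\argmax}{\operatorname{argmax}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\keywords}[1]{\medskip\par\noindent\textbf{Keywords: }#1}

\title{On the Impossibility of Convergent Nash Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Selfish play can be trapped forever in a sink that is not a Nash equilibrium.
Mirrokni and Skopalik showed that it is PSPACE-hard to tell whether this happens
when players make improving moves. Could a better rule of play avoid such sinks
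altogether? The known negative answers either restrict the players, who must be
uncoupled or payoff-improving, or rely on a continuum of exact or approximate
equilibria. For generic games, the obstacle has been conjectured to be
computational.

We prove unconditional impossibility theorems for rules that see the whole game
and have unlimited computing power, provided that they depend continuously on
the payoffs. For two-player games of a fixed size, in discrete and in continuous
time, we show that
(i) if all trajectories in all games converge to Nash equilibria, then in some
game with three equilibria, all of them regular, no equilibrium is
asymptotically stable;
(ii) if the rule rests only at Nash equilibria, and is smooth and nonsingular at
the regular ones, then on an open set of games every equilibrium is linearly
unstable; and
(iii) if the rule is smooth, rests at equilibria, and reacts to first order when
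an equilibrium is disturbed, then on an open set of games the equilibrium is
unique and linearly unstable.
In (ii) and (iii), almost no trajectory of the flow converges to an equilibrium.
The proofs replace the index of an equilibrium by a finer invariant, which is
attached to a family of games.
\end{abstract}

\keywords{Nash dynamics, sink equilibria, impossibility theorems, index theory}

\section{Introduction}
A Nash equilibrium predicts the outcome of repeated play only if play leads to
it. Goemans, Mirrokni, and Vetta~\cite{GMV05} observed that the actual outcomes
of Nash dynamics are its sinks, and that a sink need not be a single state.
Following Fabrikant and Papadimitriou~\cite{FP08}, Mirrokni and
Skopalik~\cite{MS09} asked whether a given game has a singleton sink and whether
it has any other sink. Both questions turn out to be hard for many succinct
games. Papadimitriou and Piliouras~\cite{PP19} carried the same point of view
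over to dynamics on mixed strategies.

Behind these questions lies a more basic one. Are non-singleton sinks a defect of
particular rules of play, or does every rule have them? For a single game, the
rule ``walk straight to a chosen equilibrium'' converges. Milionis,
Papadimitriou, Piliouras, and Spendlove~\cite{MPPS23} found a topological
obstruction to a strong form of convergence, but their game has a circle of
equilibria. For nondegenerate games they suggested that an impossibility theorem
must come from complexity theory instead of topology, and Biggar, Papadimitriou,
and Piliouras~\cite{BPP26} made this a formal conjecture.

A rule of play, however, is one prescription for all games, and for the usual
rules a small change in the payoffs causes a small change in behavior. Walking to
a chosen equilibrium fails this test, since an equilibrium cannot be chosen
continuously. We therefore study rules that are continuous in the payoffs. Every
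player may know all payoffs, may move against her own interest, and may perform
any computation. A {\em singleton sink} is now an asymptotically stable rest
point.

\head{{\sc Stable Convergence} problem.} Is there a rule under which all
trajectories converge to Nash equilibria, and every regular game has at least
one singleton sink?

\medskip
One may be willing to give up a set of games of measure zero, and most of the
starting points as well. This leads to a much more modest goal.

\head{{\sc Generic Convergence} problem.} Is there a smooth rule that rests only
at Nash equilibria and that, in almost every game, converges from a set of
starting points of positive measure?

\medskip
One may also suspect that the only difficulty is to choose among several
equilibria. The last problem removes this choice.

\head{{\sc Unique Equilibrium} problem.} Is there a smooth rule that stabilizes
the equilibrium in almost every game that has only one?

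\head{Our Results.}
We answer the first problem in the negative (Theorem~\ref{theo:cont}). For every
convergent rule there is a two-player game with exactly three equilibria, all
regular, that has no singleton sink. In particular, no rule is {\em uniformly
Nash-convergent} in the sense of~\cite{BPP26}, that is, convergent with a
continuous Lyapunov function in each game. An update computed from the payoffs
and the current profile by an algebraic circuit, as in the class
FIXP~\cite{EY10}, is continuous. For such dynamics, uniform Nash convergence is
thus impossible whatever the size of the circuit, and no complexity assumption
is needed.

We answer the second problem in the negative for all smooth rules whose Jacobian
is nonsingular at regular equilibria (Theorem~\ref{theo:smooth}). There is an
{\em open} set of games, and hence an open set of nondegenerate games, in which
every equilibrium is linearly unstable. We answer the third problem in the
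negative for all {\em responsive} rules, which are those that react to first
order when an equilibrium is disturbed (Theorem~\ref{theo:unique}). This last
theorem allows rest points that are not equilibria. All three results extend to
more players, and the first two extend to rules with memory
(Theorem~\ref{theo:other}).

The technique is as follows. The index of an equilibrium is the degree of the
dynamics on a small sphere around it. It is the same for all rules that rest only
at equilibria, and it equals $+1$ at a singleton sink. Every regular game has an
equilibrium of index $+1$, so the index never excludes all equilibria. When the
game moves in a family, though, we obtain a family of maps of the sphere. Its
homotopy class is again the same for all rules, and it can be nontrivial although
the index is $+1$. We build a family with two equilibria of index $+1$. One of
them is twisted by the unit complex numbers, and the other by the unit
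quaternions. Each must therefore lose stability somewhere, and a cup product
shows that they do so in the same game.

The results have limits. We do not determine how large the games must be. For
rules that are merely continuous, we do not exclude convergence to unstable
equilibria, and we do not show that the bad games have positive measure. It is
also essential that the rule does not stall in degenerate games. On the
nondegenerate games an equilibrium can be chosen continuously, and one may walk
to it with a speed that tends to zero near the degenerate games.

\head{Related Work.}
Shapley~\cite{S64} showed that fictitious play can cycle. Hofbauer and Swinkels
extended this to payoff-improving dynamics; see~\cite[Section~8.6]{HS98}. Hart
and Mas-Colell~\cite{HM03} proved impossibility for smooth {\em uncoupled}
dynamics, in which a player does not know the payoffs of the others, and Toonsi
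and Shamma~\cite{TS23} studied uncoupled dynamics with memory. The classical
examples are small and explicit. Our games are large, but we restrict neither
the information nor the incentives of the players.

The theorem of~\cite{MPPS23} applies to arbitrary dynamics on one degenerate game
and asks that the chain recurrent set be exactly the set of equilibria. The same
paper proves an analogue for approximate equilibria on a set of games of positive
measure. Soleymani et al.~\cite{SFJP26} give related barriers for first-order
equilibria. These arguments use the topology of the equilibrium set, and they do
not apply to finitely many equilibria. Biggar et al.~\cite{BPP26} show that a
tractable convergent dynamics has no tractable Lyapunov function unless
PPAD${}={}$CLS. They conjecture that any tractable convergent dynamics forces
P${}={}$PPAD. Wang~\cite{W26} constructs, for every rational game, a convergent
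dynamics that can be evaluated exactly at rational profiles in polynomial time.
In that model, complexity alone is therefore no obstacle to convergence.

The closest work in technique is that of Demichelis and Germano~\cite{DG02}.
Building on the structure theorem of Kohlberg and Mertens~\cite{KM86}, they showed
that all payoff-continuous dynamics whose rest points are the Nash equilibria are
homotopic. Lemma~\ref{lem:indep} is a version of their theorem. Demichelis and
Ritzberger~\cite{DR03} relate stability to the index, in the tradition
of~\cite{KZ84}, and homotopy obstructions to stabilization are well known in
control theory~\cite{C90,K23}. Encoding fixed point problems in imitation games
is an idea of McLennan and Tourky~\cite{MT06}. The covering argument with cup
products goes back to Lusternik and Schnirelmann, and Smale~\cite{S87} applied
it to algorithms.

\section{Preliminaries}
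\subsection{General Definitions}
\head{Games.}
Let $\G$ be the vector space of real $n\times n$ bimatrix games $G=(A,B)$. Let $X$
be the polytope of mixed profiles $z=(x,y)$, let $\Aff$ be its affine hull, and
let $T$ be the vector space parallel to $\Aff$. The dimension of $T$ is $2n-2$, and
$S$ denotes its unit sphere. Let $\Pi:\Aff\to X$ be the Euclidean nearest-point map.
For $z=(x,y)\in\Aff$, let $g_G(z)$ be the orthogonal projection of $(Ay,B^\top x)$
onto $T$. The Nash equilibria of $G$ are exactly the zeros of the map
\[
W(G,z)=\Pi\big(z+g_G(z)\big)-z,\qquad z\in \Aff,
\]
which is due to G\"ul, Pearce, and Stacchetti~\cite{GPS93}.

\head{Bonuses.}
For $b=(b_1,b_2)\in T$ let $G\oplus b=(A+b_1\mathbf 1^\top,\,B+\mathbf 1b_2^\top)$.
Then $g_{G\oplus b}=g_G+b$ on $\Aff$. For $G\in\G$, $k\in\Aff$ and $e\in T$, define
\[
\Psi(G,k,e)=(G\oplus b,\;z),\qquad\text{where } z=\Pi k-e \text{ and } b=k-z-g_G(z).
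\]
The bonus $b$ is chosen so that $z+g_{G\oplus b}(z)=k$. It follows that
\begin{equation}\label{eq:psi}
W\big(\Psi(G,k,e)\big)=e
\qquad\text{and}\qquad
\Psi\big(G,\;z+g_G(z),\;W(G,z)\big)=(G,z).
\end{equation}

\head{Regular equilibria.}
An equilibrium $z$ is {\em quasi-strict} if every pure best response has positive
probability. Consider the face of $X$ that has $z$ in its relative interior. Let
$T_z$ be its tangent space and $Q$ the orthogonal projection onto $T_z$. Let
$\K\subseteq\Aff$ be the sum of the relative interiors of this face and of its normal
cone in $T$. The set $\K$ is open and convex, and on $\K$ the map $\Pi$ is the
orthogonal projection onto the affine hull of the face. Quasi-strictness means
that $z+g_G(z)\in\K$. In this case $W$ is a polynomial near $(G,z)$, and its
derivative in $z$ is
\begin{equation}\label{eq:J}
J=Q(I+Dg_G)-I=\begin{pmatrix}Q\,Dg_G|_{T_z}&*\\0&-I\end{pmatrix}
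\quad\text{on } T=T_z\oplus T_z^\perp .
\end{equation}
The equilibrium is {\em regular} if it is quasi-strict and $J$ is invertible. A game
is regular if all its equilibria are. A regular game has finitely many
equilibria. By the implicit function theorem and compactness, all nearby games
are regular and have the same number of equilibria, which move continuously.

\subsection{Definition of dynamics}
\head{Rules.}
A {\em rule} is a continuous map $(G,z,t)\mapsto\varphi_G^t(z)\in X$, defined for
$G\in\G$ and $z\in X$, such that $\varphi^0_G$ is the identity and
$\varphi_G^{s+t}=\varphi_G^s\circ\varphi_G^t$. Time ranges either over
$\{0,1,2,\dots\}$ or over $[0,\infty)$. The rule is {\em convergent} if for all $G$ and
$z$ the trajectory $\varphi^t_G(z)$ converges to a Nash equilibrium of $G$. A
{\em singleton sink} is a rest point that is Lyapunov stable and attracts a
neighborhood in $X$. A {\em Lyapunov function} for $G$ is a continuous function $L$ on
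$X$ with $L(\varphi_G^t(z))<L(z)$ whenever $t>0$ and $z$ is not an equilibrium.

\head{Fields.}
A {\em field} is a continuous map $v:\G\times X\to T$ such that $v(G,z)$ lies in the
tangent cone of $X$ at $z$. It describes the flow $\dot z=v(G,z)$ when it is Lipschitz
in $z$, and the update $z\mapsto z+v(G,z)$ when this maps $X$ to itself. Derivatives at
boundary points refer to a local extension to $\G\times\Aff$. We use the following
classes of fields.
\begin{itemize}
\item $v$ is a {\em Nash field} if $v(G,z)=0$ implies that $z$ is an equilibrium of $G$.
\item $v$ is {\em smooth} if the Jacobian $D_zv$ exists and is continuous in $(G,z)$ near
every pair consisting of a game and a regular equilibrium. It is
{\em nonsingular} if $D_zv$ is moreover invertible at these pairs.
\item $v$ is {\em responsive} if, at every pair consisting of a game and a quasi-strict
equilibrium, it vanishes, it is $C^1$ in $(G,z)$ nearby, and its full derivative
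with respect to $(G,z)$ maps onto $T$.
\end{itemize}
The field $W$ has all of these properties, and the replicator dynamics is
responsive. Dynamics that are defined only for payoffs in $[0,1]$ are covered too:
compose them with $G\mapsto\frac12+G/(2\sqrt{1+|G|^2})$, a diffeomorphism onto an
open set of such games that preserves best responses.

A zero of a field is {\em linearly unstable} if $D_zv$ has an eigenvalue with positive
real part there. The following lemma is standard, and its proof is in
Appendix~\ref{app:unstable}.

\begin{lemma}\label{lem:unstable}
Let $v(G,\cdot)$ be $C^1$ near a linearly unstable zero $z$. Then $z$ is Lyapunov stable
neither for the flow nor for the update. The points whose trajectories converge
to $z$ under the flow form a set of measure zero. The same holds for the update if
its preimages of null sets are null.
\end{lemma}

\subsection{Facts from topology}
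We use the following classical results~\cite{H02,MS74,T62}.
\begin{description}
\item[(T1)] (Hopf.) Maps $S^m\to S^m$ of the same degree are homotopic. A map to $S^m$
from the boundary of a compact connected oriented $(m+1)$-manifold extends to the
manifold if its total degree is zero.
\item[(T2)] For a finite CW pair $(Y,Y_0)$ and $m\ge2$, every map $Y_0\to S^m$ extends to
$Y$ if $H^{j+1}(Y,Y_0;\pi_j(S^m))=0$ for all $j$.
\item[(T3)] $\pi_9(S^6)=\Z/24$ and $\pi_{10}(S^6)=0$.
\item[(T4)] The Stiefel--Whitney classes $w_j$ of a vector bundle do not change when a
trivial bundle is added, and the top class is the Euler class modulo $2$. By
Thom's formula, two bundles of the same rank have the same classes if some
fiber-preserving map between their sphere bundles has degree $\pm1$ on every fiber.
\item[(T5)] Left multiplication by unit quaternions, extended by the identity, has
infinite order in $\pi_3(GL_m(\R))$ for $m\ge4$.
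\end{description}

\section{Existence of Twisted Equilibria}
Let $(G_p)$ be a continuous family of games indexed by a compact metric space $K$. Let
$z(p)$ be a regular equilibrium of $G_p$ that is continuous in $p$, and let $J(p)$ be
its matrix~\eqref{eq:J}. We say that $z$ is {\em untwisted over $K$} if
\[
(p,u)\mapsto J(p)u\qquad\text{and}\qquad(p,u)\mapsto -u
\]
are homotopic as maps $K\times S\to T\setminus\{0\}$. When $K$ is a point, this says
that the index is $+1$. In this section we construct the games behind our results,
and we show that every Nash field sees the same twist.

\begin{theorem}\label{theo:twist}
There are an integer $n$ and a continuous family of regular $n\times n$ games $G_p$,
indexed by $P=S^1\times S^3$, with the following properties. Each $G_p$ has exactly
three equilibria $z_1(p),z_2(p),z_3(p)$, and they are continuous in $p$. If
$U_1,U_2,U_3\subseteq P$ are open and $z_i$ is untwisted over every compact subset of
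$U_i$, then $U_1\cup U_2\cup U_3\neq P$.
\end{theorem}

We first construct a family of vector fields on a cube, and then turn it into a
family of games. Let $C=[-1,1]^d$. Let $c_1,\dots,c_m$ be distinct interior points of
$C$, each having irrational coordinates whose pairwise differences are irrational.
Let $M_i(p)\in GL_d(\R)$ depend continuously on a parameter $p$ from a compact space.
A continuous family of maps $f_p:C\to\R^d$ is {\em admissible with germs
$M_1,\dots,M_m$} if
\begin{enumerate}
\item[(a)] $\langle f_p(\xi),\xi\rangle<0$ for all $\xi\in\partial C$,
\item[(b)] $f_p(\xi)=M_i(p)(\xi-c_i)$ on a neighborhood of $c_i$ that is independent of
$p$, and
\item[(c)] $f_p$ has no zeros other than $c_1,\dots,c_m$.
\end{enumerate}

Write $p=(p_1,p_2)\in P$, where $p_1$ is a unit complex number and $p_2$ is a unit
quaternion. On $\R^7=\R\oplus\mathbb C\oplus\mathbb H$, let $R_1(p_1)$ multiply the
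second summand by $p_1$, and let $R_2(p_2)$ multiply the third summand by $p_2$ from the
left. Let $\rho$ change the sign of the first summand. These three maps commute, and
$R_1$ and $R_2$ fix the first basis vector $e_1$.

\begin{lemma}\label{lem:fields}
For $d=7$ there is an admissible family over $P$ with germs
\[
M_1=-R_1(p_1),\qquad M_2=-R_2(p_2),\qquad M_3=-\rho\, R_1(p_1)R_2(p_2).
\]
\end{lemma}

\begin{proof}
Remove three small disjoint open balls around $c_1,c_2,c_3$ from $C$, and call the
remaining manifold $D$. Prescribe the value $-\xi$ on $\partial C$ and the value
$M_i(p)(\xi-c_i)$ on the $i$th small sphere. We must extend these values from
$P\times\partial D$ to a map $P\times D\to\R^7\setminus\{0\}\simeq S^6$. We do so over the
cells of $P$ in turn.

At $p=(1,1)$, the degree on $\partial C$ is $-1$, and the degrees on the small spheres
are $-1,-1,+1$. By (T1) there is an extension $f^o$ to $D$.

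Next consider $S^1\times\{1\}$. Choose an embedded closed ball $O$ in the interior of $C$
that contains the first and third small balls in its interior and avoids the
second. The map $f^o$ has degree zero on $\partial O$. By (T1) and homotopy extension,
it is homotopic relative to $\partial D$ to a map $f'$ that equals $e_1$ on $\partial O$.
Take $R_1(p_1)f'$ inside $O$ and $f'$ outside. This is continuous because $R_1$ fixes
$e_1$, and it has the prescribed boundary values. Using homotopy extension once more,
we deform this family, keeping its boundary values, so that it equals $f^o$ at
$p_1=1$. Over $\{1\}\times S^3$ we do the same with $R_2$ and a ball around $c_2$ and $c_3$.

The map is now defined on $Y_0=\big((S^1\vee S^3)\times D\big)\cup(P\times\partial D)$.
Since $P/(S^1\vee S^3)=S^4$, Lefschetz duality gives
\[
H^{j+1}\big(P\times D,Y_0;\pi_j(S^6)\big)\cong H^{j-3}\big(D,\partial D;\pi_j(S^6)\big)
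\cong H_{10-j}\big(D;\pi_j(S^6)\big).
\]
The manifold $D$ is homotopy equivalent to a wedge of three $6$-spheres, so only $j=4$
and $j=10$ can contribute. Both $\pi_4(S^6)$ and $\pi_{10}(S^6)$ vanish, and (T2)
completes the extension.
\end{proof}

The last step explains the quaternions. With two circles in place of $S^1\times S^3$,
the corresponding homotopy group is not zero.

\begin{lemma}\label{lem:games}
For every admissible family with germs $M_1,\dots,M_m$ there is a continuous family of
regular $n\times n$ games $G_p$ with exactly $m$ equilibria $z_i(p)$, each continuous in
$p$ and of constant support. Their matrices $J_i(p)$ are homotopic, as families in
$GL(T)$, to
\[
\Lambda_i\,\big(M_i(p)\oplus I\big)\,\Lambda_i'
\]
for linear isomorphisms $\Lambda_i,\Lambda_i'$ that do not depend on $p$. Moreover,
$\det J_i(p)$ has the sign of $\det(-M_i(p))$.
\end{lemma}

\begin{proof}
For a large integer $N$, the hyperplanes $\xi^a\in\frac1N\Z$ and
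$\xi^a-\xi^b\in\frac1N\Z$, where superscripts denote coordinates, cut $C$ into the
simplices of the Freudenthal triangulation. Each $c_i$ lies in the interior of a
$d$-simplex $\sigma_i$. Let $\xi_1,\dots,\xi_n$ be the vertices, and let $\hat f_p$ be the
piecewise linear interpolation of $f_p$. As $N$ grows, $\hat f_p$ converges to $f_p$
uniformly in $p$ and $\xi$, and it eventually equals $f_p$ on a fixed neighborhood of each
$c_i$. We may therefore fix $N$ so that $\hat f_p$ is admissible, the simplices $\sigma_i$
are distinct, and $\hat f_p(\xi)=M_i(p)(\xi-c_i)$ on $\sigma_i$.

Let $H(\xi)$ be the sum of the distances from $\xi$ to those hyperplanes that meet $C$.
This function is convex, and it is affine on each simplex. Let $\lambda$ be a Lipschitz
constant for it. For any $h\in\R^d$ and $\varepsilon>0$, the maximizers over $C$ of
\begin{equation}\label{eq:max}
\xi\mapsto\langle h,\xi\rangle-\varepsilon H(\xi)
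\end{equation}
form a face of the triangulation. Indeed, they form a convex set on which $H$ is
affine. Such a set crosses none of the hyperplanes, so it lies in one simplex, and
there~\eqref{eq:max} is affine.

Both players choose vertices. For a small $\varepsilon>0$, independent of $p$, define
\[
A_{jl}=\langle \xi_j,f_p(\xi_l)\rangle-\varepsilon H(\xi_j),\qquad B=I .
\]
Let $(x,y)$ be an equilibrium. Since $B=I$,
\begin{equation}\label{eq:supp}
\supp y\subseteq\argmax x\subseteq\supp x\subseteq\argmax Ay .
\end{equation}
Put $\xi=\sum_l y_l\xi_l$ and $h=\sum_ly_lf_p(\xi_l)$. Then $(Ay)_j$ is the value
of~\eqref{eq:max} at $\xi_j$. So $y$ is supported on the vertices of the maximizing face.
It follows that $y$ is the vector of barycentric coordinates of $\xi$, that
$h=\hat f_p(\xi)$, and that $\xi$ maximizes~\eqref{eq:max}.

Comparing $\xi$ with the origin gives
$\langle\hat f_p(\xi),\xi\rangle\ge-\varepsilon\lambda\sqrt d$. By (a) and compactness, this
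excludes $\xi\in\partial C$ when $\varepsilon$ is small. Thus $\xi$ is an interior
maximizer, which implies $|\hat f_p(\xi)|\le\varepsilon\lambda$. By (c) and compactness,
$\xi$ lies in the interior of some $\sigma_i$ when $\varepsilon$ is small. If $\gamma_i$ is
the gradient of $H$ on $\sigma_i$, we get $h=\varepsilon\gamma_i$, that is,
\begin{equation}\label{eq:xi}
\xi=c_i+\varepsilon M_i(p)^{-1}\gamma_i .
\end{equation}
The maximizing face is $\sigma_i$. Hence all four sets in~\eqref{eq:supp} equal the
vertex set of $\sigma_i$, and $x$ is uniform on it. Conversely, for small $\varepsilon$ the
point~\eqref{eq:xi} is interior to $\sigma_i$, and $h=\varepsilon\gamma_i$ makes $\sigma_i$
the maximizing face. So these $x$ and $y$ form a quasi-strict equilibrium $z_i(p)$.

It remains to compute $J_i$. Let $F$ be the space of vectors that sum to zero and are
supported on the vertices of $\sigma_i$, so that $T_{z_i}=F\oplus F$. The map
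$\ell:F\to\R^d$ given by $\ell\delta=\sum_j\delta_j\xi_j$ is an isomorphism. For
$\delta,\delta'\in F$ we have
$\delta^\top A\delta'=\langle\ell\delta,M_i(p)\,\ell\delta'\rangle$. Scaling the block $*$
in~\eqref{eq:J} to zero does not change the determinant, and it deforms $J_i(p)$ into
\[
(\delta,\delta',\nu)\mapsto\big(\ell^*M_i(p)\,\ell\,\delta',\;\delta,\;-\nu\big)
\qquad\text{on } F\oplus F\oplus T_{z_i}^\perp .
\]
This map is invertible and has the required form. Since $T_{z_i}^\perp$ has even
dimension, the determinant has the sign of $(-1)^d\det M_i(p)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:twist}]
Apply Lemma~\ref{lem:games} to the family of Lemma~\ref{lem:fields}, and suppose that
$U_1,U_2,U_3$ cover $P$. We have $\det J_3(p)<0$, whereas $-I$ has determinant $1$ on
$T$. So $z_3$ is not untwisted over any point, and $U_3$ is empty. Triangulate $P$ so
finely that each closed simplex lies in $U_1$ or in $U_2$. This gives subcomplexes
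$K_i\subseteq U_i$ with $K_1\cup K_2=P$.

We use cohomology modulo $2$. Let $\alpha\in H^1(P)$ and $\beta\in H^3(P)$ be the classes
pulled back from the generators for $S^1$ and $S^3$. We claim that $\alpha$ vanishes on
$K_1$ and that $\beta$ vanishes on $K_2$.

Put $R(p)=R_1(p_1)\oplus I$, acting on $\R^{2n-2}$. Since $z_1$ is untwisted over $K_1$,
Lemma~\ref{lem:games} shows that the family $R(p)$, $p\in K_1$, of self-maps of the unit
sphere is homotopic to a family that does not depend on $p$. That constant map has
degree one, so we may take it to be the identity. Let $\theta_s(p,u)$ be a homotopy with
$\theta_0(p,u)=u$ and $\theta_1(p,u)=R(p)u$. Form a vector bundle $E$ over $K_1\times S^1$
from $K_1\times[0,1]\times\R^{2n-2}$ by gluing $(p,0,u)$ to $(p,1,R(p)u)$. Then
\[
(p,s,u)\mapsto\big(p,s,\theta_s(p,u)\big)
\]
maps the trivial sphere bundle to the sphere bundle of $E$, with degree one on each
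fiber. By (T4), $w_2(E)=0$.

On the other hand, $E$ is the sum of a trivial bundle and the pullback of the complex
line bundle over $S^1\times S^1$ that is glued by multiplication with $p_1$. The section
$(p_1,s)\mapsto1-s+sp_1$ of this line bundle has a single zero, at $(-1,\frac12)$, and
this zero is transversal. So its Euler class is nonzero modulo $2$. Therefore
$w_2(E)=(\alpha|_{K_1})\times\iota$, where $\iota$ generates $H^1(S^1)$. By the K\"unneth
formula, $\alpha|_{K_1}=0$.

The argument for $K_2$ is the same. It uses $w_4$ and the quaternionic line bundle over
$S^3\times S^1$, whose section $1-s+sp_2$ again has a single transversal zero. This proves
the claim.

Consequently $\alpha$ lifts to $H^1(P,K_1)$ and $\beta$ lifts to $H^3(P,K_2)$. Their cup
product lifts to $H^4(P,K_1\cup K_2)=0$. But $\alpha\smile\beta$ generates $H^4(P)$, which
is a contradiction.
\end{proof}

Twisting was defined in terms of $W$. We now relate it to an arbitrary Nash field $v$.
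Extend $v$ to $\G\times\Aff$ by
\[
V(G,z)=v(G,\Pi z)+\Pi z-z .
\]
The vector $z-\Pi z$ lies in the normal cone at $\Pi z$, and hence
\begin{equation}\label{eq:ext}
\langle V(G,z),\,z-\Pi z\rangle\le-|z-\Pi z|^2 .
\end{equation}
So the extension has no zeros outside $X$.

\begin{lemma}[cf.~\cite{DG02}]\label{lem:indep}
Let $v$ be a Nash field. Let $z(p)$ be a regular equilibrium of $G_p$, both continuous in
$p\in K$, where $K$ is compact. Let $r:K\to(0,\infty)$ be continuous, and suppose that
$G_p$ has no other equilibrium within distance $r(p)$ of $z(p)$. Then
\[
(p,u)\mapsto V\big(G_p,\,z(p)+r(p)u\big)\qquad\text{and}\qquad(p,u)\mapsto J(p)u
\]
are homotopic as maps $K\times S\to T\setminus\{0\}$. In particular, $v$ vanishes at every
regular equilibrium.
\end{lemma}

\begin{proof}
Let $\Omega\subseteq\G\times\Aff$ be the set on which $W\ne0$. Then $V$ has no zero on
$\Omega$. Fix $G_0\in\G$ and $k_0\in\Aff$, and for $s\in[0,1]$ consider
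\[
(G,z)\mapsto V\Big(\Psi\big((1-s)G+sG_0,\;\;(1-s)(z+g_G(z))+sk_0,\;\;W(G,z)\big)\Big).
\]
By~\eqref{eq:psi}, this is a homotopy of maps $\Omega\to T\setminus\{0\}$ that starts at
$V$. It ends at $\psi\circ W$, where $\psi(e)=V(\Psi(G_0,k_0,e))$ maps $T\setminus\{0\}$ to
itself. For a fixed game, both $V$ and $W$ differ from $-z$ by a bounded term. So they
have the same degree $\pm1$ on a large sphere in $\Aff$. Thus $\psi$ has degree one and is
homotopic to the identity. We conclude that $V$ and $W$ are homotopic on $\Omega$.

Restrict this homotopy to the spheres in the statement. Then shrink $r(p)$ to a
constant $r$ so small that $W(G_p,z(p)+ru)=rJ(p)u$ for all $p$ and $u$. This proves the
first assertion. When $K$ is a point, it shows that $V$ has nonzero degree on a small
sphere around the equilibrium. So $V$ has a zero inside, which must be the center.
\end{proof}

\section{Sinks and Continuous Dynamics}
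In this section and the next, $n$ and $(G_p)_{p\in P}$ are as in
Theorem~\ref{theo:twist}. We fix $r_*>0$ smaller than every distance between two
distinct equilibria of the same game $G_p$.

\begin{theorem}\label{theo:cont}
For every convergent rule on $n\times n$ games, in discrete or continuous time, one of
the regular games $G_p$ has no singleton sink. This game has no Lyapunov function.
\end{theorem}

\begin{proof}
Under a convergent rule, every periodic point is an equilibrium. Hence
$v_t(G,z)=\varphi^t_G(z)-z$ is a Nash field for every $t>0$. Its extension is
$V_t(G,z)=\varphi_G^t(\Pi z)-z$.

Fix $i$, and let $X(p,r)$ be the set of points of $X$ at distance at most $r$ from
$z_i(p)$. Call $r\in(0,r_*)$ {\em good for $p$} if there is $t_0>0$ such that
\begin{equation}\label{eq:good}
\big|\varphi^t_{G_p}(z)-z_i(p)\big|<r/2\qquad\text{for all } z\in X(p,r)
\end{equation}
and all times $t\ge t_0$. By iteration, it suffices to check this for $t\in[t_0,2t_0]$.
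By compactness, being good is therefore an open condition on $(p,r)$, and $t_0$ can be
chosen locally uniformly. Let $U_i$ be the open set of those $p$ that have a good
radius. A singleton sink attracts a small closed ball uniformly. So $p\in U_i$ whenever
$z_i(p)$ is a singleton sink.

The good radii for a given $p$ form an interval. To see this, let $r_1<r<r_0$, where
$r_0$ and $r_1$ are good. A trajectory that starts in $X(p,r_0)$ eventually stays there.
It converges to an equilibrium, which can only be $z_i(p)$. So at some time its distance
from $z_i(p)$ is less than $r_1$. By compactness of $X(p,r_0)$, these times can be bounded
uniformly. Since $r_1$ is good, after a further bounded time all these trajectories
remain within $r_1/2$ of $z_i(p)$. Thus $r$ is good.

Now let $K\subseteq U_i$ be compact. Good radii can be chosen to be locally constant, and
their convex combinations are good. A partition of unity thus gives a continuous good
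radius $r(p)$ on $K$. By compactness, a single time $t$ satisfies~\eqref{eq:good} with
$r=r(p)$ for all $p\in K$. For $z=z_i(p)+r(p)u$ with $u\in S$, we have
$\Pi z\in X(p,r(p))$ because $\Pi$ is nonexpansive. Hence
\[
\big|V_t(G_p,z)+r(p)u\big|=\big|\varphi^t_{G_p}(\Pi z)-z_i(p)\big|<r(p)/2 .
\]
So the straight-line homotopy from $V_t(G_p,z)$ to $-r(p)u$ has no zero. By
Lemma~\ref{lem:indep}, $z_i$ is untwisted over $K$.

Theorem~\ref{theo:twist} now yields a point $p$ outside $U_1\cup U_2\cup U_3$. No
equilibrium of $G_p$ is a singleton sink, and there are no other rest points.

Finally, suppose that $G_p$ has a Lyapunov function $L$. Every minimizer of $L$ is an
equilibrium. So there is an isolated minimizer $z$, and by Lemma~\ref{lem:indep} it is a
rest point. For $c$ slightly larger than $\min L$, the points within distance $r_*$ of $z$
at which $L<c$ form an arbitrarily small neighborhood of $z$. This neighborhood is
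forward invariant, and all trajectories in it converge to $z$. Then $z$ is a singleton
sink, a contradiction.
\end{proof}

\section{Sinks and Smooth Dynamics}
For smooth dynamics, the failure survives perturbations of the game.

\begin{theorem}\label{theo:smooth}
Let $v$ be a smooth Nash field on $n\times n$ games. Then there is $p\in P$ such that
$D_zv$ has a real eigenvalue in $[0,\infty)$ at every equilibrium of $G_p$. If $v$ is
nonsingular, there is a nonempty open set of games in which every equilibrium is
linearly unstable. In these games there is no singleton sink, and almost no trajectory
of the flow converges to a Nash equilibrium.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:indep}, $v$ vanishes at each $z_i(p)$. Let $N_i(p)$ be its Jacobian
there, and let $U_i$ be the open set of those $p$ for which $N_i(p)$ has no eigenvalue in
$[0,\infty)$. Take a compact set $K\subseteq U_i$. For $p\in K$, $z\in X$ and $s\in[0,1]$,
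put
\[
v^s(p,z)=(1-s)\,v(G_p,z)+s\,\big(z_i(p)-z\big).
\]
This vector lies in the tangent cone at $z$. Uniformly in $p$ and $s$,
\[
v^s(p,z)=\big((1-s)N_i(p)-sI\big)\big(z-z_i(p)\big)+o\big(|z-z_i(p)|\big).
\]
The matrices $(1-s)N_i(p)-sI$ are invertible and form a compact set. So there is
$r\in(0,r_*)$ such that $v^s(p,z)\neq0$ whenever $0<|z-z_i(p)|\le r$. As
in~\eqref{eq:ext}, the extension $v^s(p,\Pi z)+\Pi z-z$ has no zero outside $X$. Hence it
has no zero at the points $z=z_i(p)+ru$ with $u\in S$. It equals $V(G_p,z)$ for $s=0$
and $-ru$ for $s=1$. By Lemma~\ref{lem:indep}, $z_i$ is untwisted over $K$.
Theorem~\ref{theo:twist} gives a point $p$ outside $U_1\cup U_2\cup U_3$, which proves
the first assertion.

If $v$ is nonsingular, each $N_i(p)$ has a positive eigenvalue. Every game near $G_p$ has
exactly three equilibria. They are regular and close to those of $G_p$, and $v$ vanishes
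at them. By continuity of the Jacobian, all three are linearly unstable. The remaining
assertions follow from Lemma~\ref{lem:unstable}.
\end{proof}

\section{Sinks and Games with a Unique Equilibrium}
The arguments above need several equilibria. Indeed, on the games with a unique
equilibrium, walking to that equilibrium is continuous in the payoffs. A responsive
field, however, preserves a finer invariant: the homotopy class of $J(p)$ as a family
of invertible matrices.

\begin{theorem}\label{theo:unique}
There is an integer $n$ such that, for every responsive field on $n\times n$ games, there
is a nonempty open set of games whose Nash equilibrium is unique and linearly
unstable. In these games, almost no trajectory of the flow converges to the
equilibrium.
\end{theorem}

\begin{proof}
We first construct the games. The maps $R_2(q)$, for unit quaternions $q$, are self-maps
of $S^6$ that fix $e_1$. They define an element of
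$\pi_3(\Omega^6S^6,\mathrm{id})\cong\pi_9(S^6)=\Z/24$. The map $q\mapsto q^{24}$ has
degree $24$ on $S^3$. So the family $R_2(q^{24})$ is homotopic to the constant identity
family, through families of self-maps of $S^6$. Choose $c_1$ near the origin, and run
this homotopy radially across an annulus around $c_1$. We obtain a family of maps that
equal $-R_2(q^{24})(\xi-c_1)$ inside the annulus, equal $c_1-\xi$ outside it, and have no
zero on it. This family is admissible.

Lemma~\ref{lem:games} gives regular games $G_q$, $q\in S^3$, each with a unique
equilibrium $z(q)$, of constant support. By (T5), the map $q\mapsto J(q)$ is not
null-homotopic in $GL(T)$.

Let $\Sigma$ be the set of all pairs $(G,z)$ in which $z$ is a quasi-strict equilibrium of
$G$ with this support, and let $\K$ be the open convex set associated with the
corresponding face. The map $\Psi(\cdot,\cdot,0)$ sends $\G\times\K$ into $\Sigma$.
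By~\eqref{eq:psi}, the map $q\mapsto(G_q,z(q))$ factors through it. As $\G\times\K$ is
convex, $q\mapsto(G_q,z(q))$ is null-homotopic in $\Sigma$.

At a point of $\Sigma$, the full derivative $DW$ with respect to $(G,z)$ is onto.
Variations of the bonus produce all of $T_z$, and by~\eqref{eq:J} variations of $z$
produce everything modulo $T_z$. Near this point $\Sigma$ is the zero set of $W$, so it
is a manifold with tangent space $\ker DW$. A responsive field $v$ vanishes on $\Sigma$,
and hence $Dv$ vanishes on $\ker DW$. Therefore
\[
Dv=\Gamma\cdot DW\qquad\text{on }\Sigma
\]
for a unique linear map $\Gamma(G,z):T\to T$, which is continuous in $(G,z)$. It is
invertible because $Dv$ is onto. In particular,
\[
D_zv\big(G_q,z(q)\big)=\Gamma\big(G_q,z(q)\big)\,J(q).
\]
The first factor is null-homotopic in $GL(T)$ and the second is not. So the product is
not null-homotopic. If it had no positive real eigenvalue for any $q$, the straight-line
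homotopy to $-I$ would stay in $GL(T)$, which is impossible. Thus $z(q)$ is linearly
unstable for some $q$. Uniqueness and linear instability persist in a neighborhood of
the regular game $G_q$, and Lemma~\ref{lem:unstable} completes the proof.
\end{proof}

\section{Sinks in other Games and Dynamics}
Our invariants are unchanged when contracting directions are added. For this reason,
neither more players nor more state variables help.

\begin{theorem}\label{theo:other}
(i) Theorems~\ref{theo:cont}, \ref{theo:smooth} and~\ref{theo:unique} hold for games
with any fixed finite sets of players and strategies, provided that two of the players
have sufficiently many strategies.

(ii) Let $Y\subseteq\R^m$ be a compact convex set of memory states with nonempty interior,
and let $\mu:\G\times X\to Y$ be continuous. Theorems~\ref{theo:cont}
and~\ref{theo:smooth} hold for dynamics on $X\times Y$, with the states $(z,\mu(G,z))$, for
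Nash equilibria $z$ of $G$, in the role of the equilibria. The size of the games does not
depend on $m$.
\end{theorem}

\begin{proof}
(i) The two players play the games constructed above and ignore the others. Their
additional strategies are strictly dominated, and every other player has a strictly
dominant strategy. The equilibria do not change, and up to homotopy each matrix $J$
gains a summand $-I$. This changes neither the sign of $\det(-J)$ nor the classes
in (T4) and (T5). The definitions of $W$ and $\Psi$, and the identities~\eqref{eq:psi},
are the same for any number of players. The only difference is that $W$ is now smooth,
rather than affine, in $z$ near a regular equilibrium. In Lemma~\ref{lem:indep} we
therefore finish with a straight-line homotopy from $W(G_p,z(p)+ru)$ to $rJ(p)u$.

(ii) Write $\omega\in\R^m$ for the memory. Replace $W$ and $\Psi$ by
\[
\widetilde W(G,z,\omega)=\big(W(G,z),\;\mu(G,\Pi z)-\omega\big),\qquad
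\widetilde\Psi(G,k,e,e')=\big(G',\;z,\;\mu(G',\Pi z)-e'\big),
\]
where $(G',z)=\Psi(G,k,e)$ in the second formula. These maps satisfy the analogues
of~\eqref{eq:psi}, and $\widetilde W$ differs from $-(z,\omega)$ by a bounded term. So the
proof of Lemma~\ref{lem:indep} shows that the extension of every Nash field on
$X\times Y$ is homotopic to $\widetilde W$ away from the zeros of $\widetilde W$.

On a small sphere around the $i$th equilibrium state of $G_p$, move $\mu(G_p,\Pi z)$
linearly to $\mu(G_p,z_i(p))$. No zero appears, since the first component of
$\widetilde W$ vanishes only if $z=z_i(p)$, and there nothing moves. Hence
Lemma~\ref{lem:indep} holds with $J_i(p)\oplus(-I)$ in place of $J_i(p)$. As in (i), so
does Theorem~\ref{theo:twist}. The proofs of Theorems~\ref{theo:cont}
and~\ref{theo:smooth} now apply unchanged to the convex set $X\times Y$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:unstable}}\label{app:unstable}
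Extend $v(G,\cdot)$ to $\Aff$ so that it is $C^1$ near $z$ and, in the case of the flow,
Lipschitz everywhere. Let $F$ be the update map or the time-one map. In both cases
$DF(z)$ has an eigenvalue of modulus greater than one. Split $T=T^+\oplus T^-$ into
invariant subspaces, where $T^+\ne0$ belongs to the eigenvalues of modulus greater than
one. Choose norms on these subspaces and constants $1<\kappa^-<\kappa^+$ such that
$DF(z)$ stretches vectors of $T^+$ by at least $\kappa^+$ and vectors of $T^-$ by at most
$\kappa^-$. Use the maximum of the two norms on $T$. On a small closed ball around $z$, the
map $F-DF(z)$ is $\varepsilon$-Lipschitz, where
$\kappa^-+\varepsilon<\kappa^+-\varepsilon$.

Let $Z$ be the set of points whose forward orbits under $F$ stay in this ball, and let
$(\delta^+,\delta^-)$ be the difference of two points of $Z$. If $|\delta^+|>|\delta^-|$,
then this inequality persists under $F$, and $|\delta^+|$ grows by a factor of at least
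$\kappa^+-\varepsilon>1$ in each step. This is impossible in a bounded ball. So $Z$ lies
in a Lipschitz graph over $T^-$ and has measure zero. Every neighborhood of $z$ in $X$ has
positive measure, and therefore $z$ is not Lyapunov stable.

Every point whose trajectory converges to $z$ belongs to $\bigcup_{j\ge0}F^{-j}(Z)$. This
set meets $X$ in a null set: for the update by assumption, and for the flow because its
time-one map is bi-Lipschitz.\qed

\end{document}
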